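# The stable genus of two Heegaard surfaces can approach 2g and is PSPACE-hard to compute

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed hyperbolic 3-manifolds with two genus g Heegaard surfaces that need g − O(g^{2/3}) stabilizations to become equivalent, even if their sides may be exchanged and arbitrary homeomorphisms are allowed. The best previous lower bound for closed manifolds and unoriented surfaces was g/2. We also prove that the isotopy problem for Heegaard surfaces is PSPACE-hard. Both results come from an exact formula for the stable genus in terms of feedback arc sets of a directed graph.

## 1. Introduction

All manifolds are orientable. By the Reidemeister–Singer theorem, two Heegaard surfaces Σ, Σ′ of a closed 3-manifold M have a common stabilization. Its least genus is the *stable genus*. There are three versions,

st⁺(Σ,Σ′) ≥ st(Σ,Σ′) ≥ stʰ(Σ,Σ′).

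For st⁺ the stabilizations must be isotopic preserving chosen sides. For st they must be isotopic as surfaces. For stʰ they must be related by a homeomorphism of M. The stabilization problem asks how large these numbers can be, given the genera p ≥ q of Σ and Σ′.

**Known upper bounds.** Rubinstein and Scharlemann [RS] proved a linear bound for non-Haken manifolds. Johnson gave a bound in terms of the inflection points and cusps of a graphic [J1], and later the bound 3p/2 + 2q − 1 [J3]. As far as I know, it is open whether p + q always suffices.

**Known lower bounds.** Hass, Thompson and Thurston [HTT] showed that st⁺ can equal 2g when p = q = g. Their two splittings are one surface with its sides exchanged, so st = g for them. Bachman [B] obtained 2g − 4 in manifolds with boundary, where the boundary marks a side. For st in closed manifolds, the known examples reach only 3g/2. Johnson [J2] found surfaces of genera 2k and 2k − 1 with stable genus 3k − 1, and Takao [Ta] found two of genus 2k with stable genus 3k. See also [B].

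We show that p + q is approached without marking a side.

**Theorem A.** For all integers p ≥ q ≥ 2, some closed hyperbolic 3-manifold has Heegaard surfaces Σ, Σ′ of genera p and q with

stʰ(Σ,Σ′) ≥ p + q − 20⌈(pq)^{1/3}⌉.

For infinitely many g, some closed hyperbolic 3-manifold of Heegaard genus g has two genus g Heegaard surfaces with

2g − 9g^{2/3} ≤ stʰ = st = st⁺ ≤ 2g.

I do not prove that p + q is a general upper bound. Theorem A shows that if it is, then it is asymptotically optimal in all three senses and for every fixed ratio p/q.

One can also ask to compute the stable genus of a given pair. Computing Heegaard genus is NP-hard [BDS], but I know of no earlier hardness result for comparing two Heegaard surfaces.

**Theorem B.** Given a triangulated closed 3-manifold and two Heegaard surfaces of the same genus, each a subcomplex, it is PSPACE-hard to decide whether they are isotopic. It is also PSPACE-hard to decide whether they are related by a homeomorphism. Both statements hold when the manifold is promised to be hyperbolic.

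So computing any version of the stable genus is PSPACE-hard. Unless NP = PSPACE, neither isotopy nor non-isotopy of Heegaard surfaces has certificates checkable in polynomial time.

### The formula

A *network* is a finite connected directed graph Γ, with an integer weight w(e) ≥ 2 on each edge, such that:

- there are no loops or directed 2-cycles;
- at each vertex v, the sets in(v) and out(v) of incoming and outgoing edges each have two elements;
- w(in(v)) = w(out(v)), where the weight of a set is the sum of its weights. We call this common value w(v).

A *feedback set* is a set of edges meeting every directed cycle. There are two *moves* between feedback sets:

1. Add or delete one edge.
2. *Fire* a vertex v: pass between T₁ ∪ in(v) and T₁ ∪ out(v), where T₁ has no edge at v.

Let β(T,T′) be the least number c such that T and T′ are joined by moves through feedback sets of weight at most c. Put b = b₁(Γ) and G₀ = b + 2w(E(Γ)).

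**Theorem C.** For each network Γ there is a closed hyperbolic 3-manifold M in which every feedback set T determines a Heegaard surface Σ_T of genus b + 2w(T), and

st⁺(Σ_T,Σ_{T′}) = st(Σ_T,Σ_{T′}) = stʰ(Σ_T,Σ_{T′}) = b + 2β(T,T′).

The Heegaard genus of M is b + 2 min_T w(T).

The proof uses Johnson's notion of spanning [J2] and a distance argument in the style of [Ha, ST]. Gluing blocks along a graph to control Heegaard splittings follows [B, BDS]. The main new step is Lemma 4.3. It is a homological count that adds up handles detected at *different* levels of one sweep-out, and this makes the lower bound exact.

## 2. The manifold

For each edge e choose:

- a closed surface F_e of genus w(e);
- a rose R_e ⊂ F_e with 2w(e) petals and base point o_e, whose complement is an open disc;
- a closed disc D_e ⊂ F_e meeting R_e only at o_e ∈ ∂D_e.

Given two edges e and e′, glue F_e × [0,1] to F_{e′} × [0,1] by identifying D_e × 1 with D_{e′} × 1, matching base points. The result is a compression body C(e,e′). Its positive boundary has genus w(e) + w(e′) and contains the rose R_e ∨ R_{e′}, whose complement is a disc. By an outermost arc argument, the gluing disc is the only essential disc of C(e,e′) up to isotopy.

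For each vertex v take a closed surface F_v of genus w(v) with base point o_v. Form the *block*

X_v = C(in(v)) ∪ (F_v × [0,1]) ∪ C(out(v)).

Here the two positive boundaries are glued to F_v × 0 and F_v × 1, matching base points. The two essential discs give curves c_v⁻ and c_v⁺ in F_v. Let d_v be their distance in the curve graph. Using powers of a pseudo-Anosov map, choose the gluings so that

(D) d_v ≥ 80G₀ for every v.

Each F_e occurs in the boundary of two blocks. Identify the two copies to obtain M, with all gluings compatible with orientations. We call the surfaces F_e ⊂ M the *faces*.

For the statement about stʰ only, we also require:

(R) Either the d_v are pairwise distinct, or every automorphism of the undirected weighted graph underlying Γ fixes every vertex.

We prove Theorem C for every M satisfying these conditions.

A manifold with a Heegaard splitting of distance at least 3 has no essential sphere, disc, annulus or torus [CG, Ha, Sc]. This applies to each block. Hence the faces are incompressible, and M is irreducible, atoroidal and Haken.

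There is a map M → Γ that is onto on fundamental groups and sends each block into a tree. In particular b₁(M) ≥ b ≥ 2, so M is not a small Seifert space. By Thurston's hyperbolization theorem, M is hyperbolic.

## 3. The Heegaard surfaces and the upper bound

Let Γ̂ ⊂ M be the union of all the arcs o_e × [0,1] and o_v × [0,1]. It is a graph homotopy equivalent to Γ. For a feedback set T define

K_T = Γ̂ ∪ ⋃_{e∈T} R_e,  Σ_T = ∂N(K_T),

where R_e lies in the face F_e. The surface Σ_T has genus b + 2w(T). We call N(K_T) its lower side.

Each edge e has two *walls* R_e × [0,1]. Write I_e for the one in the block at its head and O_e for the one in the block at its tail. Choose a small open disc Δ_v ⊂ F_v missing the roses at both ends of F_v × [0,1], and put Y_v = (F_v − Δ_v) × [0,1].

Each wall, and each Y_v, collapses onto the union of its arc of Γ̂ and the rose at either chosen end. We will use the fact that collapsing does not change the isotopy class of a regular neighbourhood.

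For a linear order σ of the vertices, let back(σ) be the set of edges whose head precedes their tail. Call σ *compatible* with T if back(σ) ⊂ T. A set of edges is a feedback set exactly when it has a compatible order.

**Lemma 3.1.** Σ_T is a Heegaard surface.

*Proof.* Let v₁, …, v_r be an order compatible with T. Put L₀ = K_T. Obtain L_i from L_{i−1} by adding Y_{v_i}, the walls I_e for e ∈ in(v_i), and the walls O_e for e ∈ in(v_i) − T.

Then L_i collapses onto L_{i−1}. Indeed, no wall O_e with tail v_i is present yet, so Y_{v_i} collapses towards its incoming end. Next collapse the two walls I_e towards their faces. If e ∉ T, continue across O_e to the block at the tail of e, whose Y already lies in L_{i−1}.

It therefore suffices to show that the exterior of L_r is a handlebody. Let L be the union of Γ̂, all the Y_v and all the walls.

The exterior of L in X_v consists of three balls glued in a row along two discs. There is one ball in each compression body and one over Δ_v. So this exterior is a ball, and it meets each face of X_v in one disc. Thus the exterior of L in M is a handlebody.

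Finally, L_r is obtained from L by deleting the open 2-cells of the walls O_e with e ∈ T. This adds 1-handles to the exterior. ∎

**Proposition 3.2.** st⁺(Σ_T,Σ_{T′}) ≤ b + 2β(T,T′).

*Proof.* If a spine of a handlebody of one Heegaard splitting is a subgraph of such a spine of another, then the second splitting is a stabilization of the first. This is Lei's lemma [J3, §1], a consequence of the classification of splittings of handlebodies [STh]. So adding an edge to T stabilizes Σ_T.

Now consider firing v. Take the union of K_{T₁}, Y_v and the four walls in X_v. It collapses towards the incoming faces onto K_{T₁∪in(v)}, and towards the outgoing faces onto K_{T₁∪out(v)}. So firing preserves the isotopy class of the lower handlebody.

Stabilizations of a given genus are unique. Along an optimal sequence of moves, all the surfaces therefore have the same stabilization of genus b + 2β(T,T′). ∎

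## 4. Reading a feedback set from a sweep-out

Each compression body in X_v has a spine consisting of two faces and an arc joining them. Extend the product F_v × [0,1] to an identification of F_v × ℝ with the complement in X_v of these two spines, standard near the arcs. Write F_v^t for the level at height t. The incoming faces lie towards t = −∞.

Let S be a closed separating surface with a lower and an upper side. A level F_v^t is *low* if the complement of some open disc in it lies strictly on the lower side of S. Define *high* in the same way. No level is both, since two discs cannot cover F_v.

We say that S *spans v positively* if there are t < t′ with F_v^t low and F_v^{t′} high. It *spans v negatively* if there are t < t′ with F_v^t high and F_v^{t′} low. All these conditions survive small perturbations of S.

A *sweep-out* of a Heegaard splitting is a product foliation {S_s}, s ∈ ℝ, of the complement of spines of its two handlebodies. Let A_s be the handlebody below S_s. Any collar of a Heegaard surface extends to a sweep-out.

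A *reading* of a sweep-out is a choice of distinct numbers s_v and signs ε_v such that S_{s_v} spans v with sign ε_v. Order the vertices by the numbers s_v, and define

E_v⁺ = {e ∈ in(v) : the tail of e is later than v},

E_v⁻ = {e ∈ out(v) : the head of e is later than v}.

The *set of the reading* is the disjoint union of the sets E_v^{ε_v}.

This is a feedback set. If v is the earliest vertex of a directed cycle, then the cycle has one edge in E_v⁺ and one in E_v⁻. If all signs are positive and the order is σ, the set of the reading is back(σ).

**Lemma 4.1.** Let σ be compatible with T. Then Σ_T, and each of its stabilizations, has a sweep-out with a reading whose order is σ and whose signs are all positive.

*Proof.* In the proof of Lemma 3.1, let L_i′ be L_i with Y_{v_i} replaced by its part of height at most 1/2. Then L_i collapses to L_i′, and L_i′ collapses to L_{i−1}.

Choose thin, strictly nested regular neighbourhoods of L₁′, …, L_r′. By the regular neighbourhood theorem, the regions between their boundaries are products. So these boundaries are levels of a sweep-out for Σ_T.

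For the i-th boundary, F_{v_i}^{1/4} is low. The level F_{v_i}^{3/4} is high, because it meets L_i′ in one point.

For a stabilization, add the same small trivial loops, based on Γ̂ inside a compression body, to all these complexes. ∎

### Finding a low or high level

Call a closed surface S *tame* if for every v:

- S contains neither spine arc of X_v;
- each level of the function t on S ∩ (F_v × ℝ) has at most three critical points, each with local form ±x² ± y^k for some 2 ≤ k ≤ 4.

By multijet transversality, every member of a generic two-parameter family of embedded surfaces is tame. Indeed, failure of either condition has codimension at least three.

**Lemma 4.2.** Let S be a tame connected surface of genus G, with 2 ≤ G ≤ G₀. For each v, some level F_v^t is transverse to S and meets it only in curves that are inessential in F_v^t.

*Proof.* Suppose not. Call an intersection curve *visible* if it is essential in its level. For a regular value t, let δ(t) be the least distance from c_v⁻ to a visible curve at height t.

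For t ≪ 0, the level contains a small meridian of the incoming spine arc that misses S. This meridian is isotopic to c_v⁻, so δ(t) ≤ 1. In the same way, δ(t) ≥ d_v − 1 for t ≫ 0.

The critical values are discrete. Consider the multicurves just above and just below one of them, projected to F_v. They can be made disjoint outside at most three small discs, and each has at most two arcs in each disc. So their intersection number is at most 12. By the bound d ≤ 2 + 2 log₂ i for curves with intersection number i ≥ 1 [He], δ changes by at most 13 across a critical value.

We can therefore choose regular values t₀ < … < t_m such that successive values of δ differ by at most 13, and

δ(t₀) ≤ 1,  δ(t_m) ≥ d_v − 1,  2 ≤ δ(t_i) ≤ d_v − 2 for 0 < i < m.

Let 𝓔 be the collection of visible curves at the heights t₁, …, t_{m−1}.

*Every curve of 𝓔 is essential in S.* Otherwise, at some such height t_i, choose a visible curve bounding a disc in S, innermost among such curves. The other intersections of this disc with F_v^{t_i} are inessential in that level. So the curve is null-homotopic in M cut along F_v^{t_i}. Since the faces are incompressible, it is null-homotopic in one of the two compression bodies of X_v. By Dehn's lemma it is isotopic to c_v⁻ or c_v⁺. This contradicts the bounds on δ(t_i).

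Now cut S along 𝓔. No piece is a disc. A piece of Euler characteristic χ < 0 has at most 3|χ| boundary curves. So the non-annular pieces have at most 6G − 6 boundary curves in total.

Let γ ∈ 𝓔 be a curve whose isotopy class in F_v occurs at neither t₁ nor t_{m−1}. Suppose γ bounds an annular piece, with other boundary curve γ′. Cut this annulus along all the chosen levels. The component adjacent to γ is a planar surface in F_v × ℝ. Its boundary curves, other than γ and possibly γ′, are null-homotopic there. Since γ is not null-homotopic, γ′ must occur, and it is isotopic to γ in F_v.

Repeat this argument across γ′. Since S is not a torus, we eventually reach a non-annular piece. So at most 6G − 6 isotopy classes of curves in 𝓔 occur at neither t₁ nor t_{m−1}.

Curves at a single height are disjoint, so they have at most two different distances from c_v⁻. Hence δ(t₁), …, δ(t_{m−1}) take at most 6G − 2 values. This gives d_v − 2 ≤ 13(6G − 1), contradicting (D). ∎

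If S is separating, the level given by Lemma 4.2 is low or high, because all its intersection curves lie in one disc.

### Counting handles

**Lemma 4.3.** Suppose a sweep-out of genus G has a reading with set T. Then

G ≥ b + 2w(T).

Suppose in addition that S_{s_v} spans one particular vertex v with both signs. Put T₀ = ⋃_{u≠v} E_u^{ε_u}. Then at least one of the following holds:

(i) G ≥ b + 2(w(T₀) + w(E_v⁺) + w(E_v⁻));

(ii) G ≥ b + 2(w(T₀) + w(v)).

*Proof.* Use rational coefficients. Inclusions identify all the groups H₁(A_s) with one vector space H of dimension G. A 2-chain in M whose boundary misses A_s defines a linear functional on H, by intersection with cycles in A_s.

For each vertex u, the incoming compression body identifies H₁(F_u) with the orthogonal sum of the symplectic spaces H₁(F_e), e ∈ in(u). The outgoing one does the same for out(u). Let V_u ⊂ H₁(F_u) be the sum of the summands indexed by E_u^{ε_u}. It is symplectic, of dimension 2w(E_u^{ε_u}).

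Choose a low level P_u and a high level Q_u witnessing the sign ε_u for S_{s_u}. Every class in H₁(P_u) has a representative avoiding any given disc. So it has a representative in the low part of P_u, which lies in A_{s_u}. This defines a linear map x_u : V_u → H.

*Claim: the sum of these maps, ⊕_u V_u → H, is injective.*

Let e ∈ E_u^{ε_u}, let u′ be its other endpoint, and let γ be a cycle in F_e. In X_u, the cycle γ is homologous to a cycle in the high part of Q_u, by a chain in the compression body between F_e and Q_u. By the definition of the sign, this compression body contains P_u. In X_{u′}, the cycle γ is likewise homologous to a cycle in the high part of Q_{u′}.

Together these homologies form a 2-chain Z_γ in X_u ∪ X_{u′}. Since s_{u′} > s_u, its boundary misses A_{s_u}. The resulting functional on H has two properties.

- It vanishes on the image of x_y for every vertex y earlier than u. Those classes are represented in A_{s_y} ⊂ A_{s_u} by cycles in the interior of X_y, which Z_γ misses.
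- On x_u(η) it has the value ±γ·η. This holds because Z_γ ∩ P_u represents γ in H₁(F_u).

Suppose that Σ_u x_u(η_u) = 0, and let u be the latest vertex with η_u ≠ 0. Applying these functionals shows that η_u is orthogonal to V_u. Since V_u is symplectic, this is impossible. The claim follows.

The map H → H₁(M) → H₁(Γ) is onto. It kills every x_u(V_u), since these cycles lie in single blocks. Therefore G ≥ b + Σ_u dim V_u = b + 2w(T).

Now suppose v is spanned with both signs. Then X_v has three levels which, in order of height, are either low–high–low or high–low–high.

In the first case, use both low levels, with the subspaces indexed by E_v⁺ and E_v⁻ respectively. The chains for either one stop at the middle level, so they miss the other. The same argument gives (i).

In the second case, use the middle level with V_v = H₁(F_v). For Z_γ take a homology in F_v × ℝ between representatives of γ in the high parts of the two outer levels. The same argument gives (ii). ∎

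## 5. Proof of Theorem C

**Proposition 5.1.** Suppose two sweep-outs of genus G ≤ G₀ have isotopic Heegaard surfaces. Suppose they have readings with all signs positive and with orders σ and σ′. Then

G ≥ b + 2β(back(σ), back(σ′)).

*Proof.* Reversing the second sweep-out reverses its order and makes all its signs negative. The set of its reading is still back(σ′). So, after reversing it if necessary, we may assume the isotopy preserves sides.

By uniqueness of collars, we may also assume the isotopy matches the two sweep-outs on a compact range of levels containing the second reading. Moving the first sweep-out by the isotopy gives a family S_{τ,s}, with τ ∈ [0,1], that has the given readings at its two ends. Perturb the isotopy so that every S_{τ,s} is tame. The readings at the ends persist.

Fix v. Let 𝓛 be the set of (τ,s) for which some level of X_v is low, and let 𝓗 be the set for which some level is high. These sets are open, and by Lemma 4.2 they cover [0,1] × ℝ.

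For fixed τ, the set 𝓛 is closed under increasing s, and 𝓗 is closed under decreasing s. Neither is empty. Indeed, a generic level of X_v meets the spines of the sweep-out in finitely many points, so it is high for s ≪ 0 and low for s ≫ 0.

So 𝓛 ∩ 𝓗 is open and meets each line {τ} × ℝ in a nonempty interval. It therefore contains the graph of a piecewise linear function s_v(τ) with the prescribed values at the ends.

At every point of this graph, v is spanned with some sign, and spanning with a given sign is an open condition. So we can choose a piecewise constant valid sign ε_v(τ), with the prescribed values at the ends, that changes only at times when both signs are valid.

Do this for all v, in general position. We then have a reading for all but finitely many τ. By Lemma 4.3, its set has weight at most c = (G − b)/2. At each exceptional time exactly one of two things happens.

*Two values s_u and s_v cross.* The set changes only on edges joining u and v. These edges all point in the same direction, so the set of a reading contains all of them or none. Hence the sets before and after the crossing are nested. They are joined by additions or deletions within weight c.

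*One sign ε_v changes.* The two sets are T₀ ∪ E_v⁺ and T₀ ∪ E_v⁻. In case (i) of Lemma 4.3, pass through their union. In case (ii), let T₁ be T₀ with its edges at v removed, and use the sequence

T₀ ∪ E_v⁺ ⊂ T₀ ∪ in(v) ⊃ T₁ ∪ in(v) → T₁ ∪ out(v) ⊂ T₀ ∪ out(v) ⊃ T₀ ∪ E_v⁻.

The arrow is a firing. Each term is a feedback set of weight at most w(T₀) + w(v) ≤ c.

Thus back(σ) and back(σ′) are joined by moves within weight c. ∎

**The formula for st and st⁺.** Put G = st(Σ_T,Σ_{T′}). Proposition 3.2 gives G ≤ G₀. Choose orders σ and σ′ compatible with T and T′.

By Lemma 4.1 and Proposition 5.1, back(σ) and back(σ′) are joined within weight (G − b)/2. They are subsets of T and T′, which also have weight at most (G − b)/2. So G ≥ b + 2β(T,T′). Together with Proposition 3.2, this proves the formula for st and st⁺.

**The Heegaard genus.** The proof of Proposition 5.1 shows that every generic sweep-out of genus at most G₀ has a reading. The formula for the Heegaard genus then follows from Lemmas 3.1 and 4.3.

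**The formula for stʰ.** Assume (R), and let h be a homeomorphism of M. We isotope h so that it preserves all the levels F_v^t with 0 ≤ t ≤ 1.

Apply Lemma 4.2 to a generic copy of the incompressible surface h(F_e). Removing inessential intersections makes it disjoint from one level in each block. The manifold cut along these levels consists of product neighbourhoods of the faces, glued along discs. We can isotope h(F_e) off those discs. It then lies in a product, so it is isotopic to a face.

Distinct faces are not parallel. By Waldhausen's results on disjoint isotopic incompressible surfaces [W], we may assume that h permutes the faces, and hence the blocks.

Suppose h(X_u) = X_v. Then w(u) = w(v), since each is half the total genus of the boundary. Scharlemann and Tomova [ST] proved that a genus γ Heegaard surface of distance greater than 2γ is the only Heegaard surface of its genus, up to isotopy. So h(F_u^{1/2}) is isotopic in X_v to F_v^{1/2}, and d_u = d_v.

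Under either alternative in (R), it follows that h fixes every block. Since Γ has no directed 2-cycles, h also preserves the set of incoming faces of each block. After an isotopy it therefore preserves each F_v^{1/2} and its sides, and then each level F_v^t with 0 ≤ t ≤ 1.

Consequently, h carries each sweep-out of Lemma 4.1 to a sweep-out with the same reading. Proposition 5.1 now gives the same lower bound for stʰ. ∎

## 6. Proof of Theorem A

Fix integers n ≥ m ≥ 4 and W ≥ 2, and put N = mn − 1. Let Γ have vertex set ℤ/N, *horizontal* edges x → x + 1, and *vertical* edges x → x + m. Give every edge weight W. This is a network with b = mn.

For a feedback set, let h and k be its numbers of horizontal and vertical edges. Firing changes neither number.

**Lemma 6.1.** Every feedback set satisfies at least one of

(1) mh + k ≥ N − m − 1,

(2) h + nk ≥ N − n − 1.

*Proof.* The *row* at x is the undirected cycle with vertices x, x + 1, …, x + m. It has m horizontal edges and one vertical edge. The *column* at y is the undirected cycle with vertices y, y + m, …, y + nm = y + 1. It has n vertical edges and one horizontal edge.

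Every row meets every column, because the vertices of a column go round ℤ/N with gaps at most m.

Choose an order compatible with the feedback set. Let J be the longest initial segment containing no whole row and no whole column, and let z be the next vertex.

Suppose J ∪ {z} contains a column. Then every row that misses z meets J, and it also meets the complement of J. There are N − m − 1 such rows. Each has at least two edges joining J to its complement.

As many horizontal edges enter J as leave it, and those entering J belong to the feedback set. So at most 2h horizontal edges join J to its complement. Likewise, at most 2k vertical edges do.

Each horizontal edge lies in m rows, and each vertical edge lies in one. Hence 2mh + 2k ≥ 2(N − m − 1), which is (1).

If J ∪ {z} contains a row, the same argument with columns gives (2). ∎

Order the vertices x by the residue of nx in {0, …, N − 1}, and let T be the set of backward edges. Since nm ≡ 1 mod N, it has (h,k) = (n,1). Order the vertices by the residue of x, and let T′ be the set of backward edges. It has (h,k) = (1,m).

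**Lemma 6.2.** β(T,T′) ≥ W(m + n − 4).

*Proof.* Inequality (1) fails for T′ and holds for T. In any sequence of moves from T′ to T, consider the first set satisfying (1). The preceding set satisfies (2), by Lemma 6.1. The move between them increased mh + k, so it added an edge. Hence the new set satisfies both inequalities.

Add n − 1 times (1) to m − 1 times (2). The result is N(h + k) ≥ N(m + n − 4). ∎

The surfaces Σ_T and Σ_{T′} have genera

p₀ = mn + 2W(n + 1),  q₀ = mn + 2W(m + 1).

Also β(T,T′) ≤ w(T ∪ T′). By Theorem C, all three stable genera equal one number G, and

mn + 2W(m + n − 4) ≤ G ≤ p₀ + q₀ − mn. (3)

**Arbitrary p and q.** Put

W = ⌈(pq)^{1/3}⌉,  n = ⌊p/(2W)⌋ − 2,  m = ⌊q/(2W)⌋ − 2.

If m < 4, then q < 12W and the asserted bound is less than p. In that case any closed hyperbolic manifold of Heegaard genus two will do.

Otherwise mn ≤ pq/(4W²) ≤ W/4, so p₀ ≤ p and q₀ ≤ q. Stabilize Σ_T and Σ_{T′} to genera p and q. This cannot lower their stable genus, which by (3) is at least

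2W(m + n − 4) ≥ p + q − 20W.

**Minimal genus examples.** Take m = n and W = n². Both surfaces have genus g = 2n³ + 3n², and (3) gives

2g − 9g^{2/3} ≤ 2g − 13n² ≤ G ≤ 2g.

There is a directed cycle made of n − 1 horizontal steps followed by n − 1 vertical steps. Each edge lies in exactly n − 1 of its N translates. So every feedback set has at least N/(n − 1) = n + 1 edges. By Theorem C, the Heegaard genus of M is g. ∎

## 7. Proof of Theorem B

We reduce from *vertex cover reconfiguration*, which is PSPACE-complete [I]. The input is a graph Λ with ν vertices, an integer k ≤ ν, and two vertex covers U and U′ of size at most k. The question is whether U can be changed to U′, adding or deleting one vertex at a time, through vertex covers of size at most k. We may assume Λ has an edge.

The construction adapts Karp's reduction from vertex cover to feedback arc set [K]. Rotating vertex orders in a balanced directed graph is an idea used by Perrot and Pham [PP].

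### The network

We build Γ from edge-disjoint directed cycles called *wires*. Each vertex lies on two wires, and the weight is constant along each wire.

Start with the following directed paths, for each vertex x or y of Λ and each ordered adjacent pair (x,y).

| Path | Its vertices, in order |
|---|---|
| ℓ_x | x⁻, x⁺ |
| P_x | x⁺, then the vertices p_{xy} for all y adjacent to x |
| A_{xy} | p_{xy}, q_{xy} |
| Q_y | the vertices q_{xy} for all x adjacent to y, then y⁻ |

Number these paths 1, …, r. Extend path j by a new first vertex a_j and a new last vertex z_j. Close it to a wire with a *return edge* z_j → a_j.

Add one more wire, the *clock*. It visits a₁, …, a_r, z₁, …, z_r and closes with the return edge z_r → a₁.

Give the wires ℓ_x weight 2. Give each other numbered wire j the weight 2ν + j. Give the clock a weight one more than the total weight of all the other edges. This is a network, and its size and weights are polynomial in ν.

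Let T_ret be the set of return edges, and let e_x be the edge x⁻ → x⁺. For a set U of vertices of Λ, put

T_U = T_ret ∪ {e_x : x ∈ U}.

In Γ − T_ret, no directed cycle meets the clock, and every directed cycle uses some e_x. A directed path from x⁺ to y⁻ avoiding the clock and all the edges e_x exists exactly when x and y are adjacent. Hence T_U is a feedback set exactly when U is a vertex cover.

**Lemma 7.1.** Put c = w(T_ret) + 2k. The reconfiguration instance has answer yes if and only if β(T_U,T_{U′}) ≤ c.

*Proof.* A sequence of vertex covers gives a sequence of feedback sets directly.

Conversely, suppose β(T_U,T_{U′}) ≤ c. A *rotation* of an order moves its first vertex to the end, or does the reverse. It changes back(σ) by a firing, so it preserves w(back(σ)). We use three facts.

- Two orders compatible with one feedback set are joined by adjacent transpositions through orders compatible with that set.
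- Nested feedback sets have a common compatible order.
- The sets T₁ ∪ in(v) and T₁ ∪ out(v) have compatible orders differing by a rotation. To see this, put v first.

So there is a sequence of orders σ, each with w(back(σ)) ≤ c, in which consecutive orders differ by an adjacent transposition or a rotation. We may take the first and last orders to be compatible with T_U and T_{U′} respectively, and to begin with a₁.

For each σ, let σ* be its cyclic shift beginning with a₁. Put

U(σ) = {x : e_x ∈ back(σ*)}.

The clock's return edge is backward in σ*. Since c is less than twice the clock's weight, all other clock edges are forward. Therefore every return edge is backward. The remaining backward edges weigh at most 2k in total, so they all lie on the wires ℓ_x.

It follows that |U(σ)| ≤ k. Also U(σ) is a vertex cover. Indeed, for each edge xy of Λ there is a directed cycle through e_x and e_y whose other edges are non-return edges of the wires P, A and Q. Those edges are forward, so e_x or e_y is backward.

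A rotation of σ leaves σ* unchanged. An adjacent transposition changes σ* by moving a single vertex, so it changes U(σ) by at most one element. The first and last covers are subsets of U and U′. This gives the required reconfiguration. ∎

**The network satisfies (R).** An automorphism of the undirected weighted graph preserves each wire other than the ℓ_x, since these wires have distinct weights. It fixes p_{xy}, the only common vertex of P_x and A_{xy}, and likewise q_{xy}. So it fixes each wire A_{xy} pointwise.

It therefore fixes at least four vertices of the clock, and hence the whole clock. Every wire P_x or Q_x now has two adjacent fixed vertices, so it too is fixed pointwise. These wires together contain all the vertices.

### The triangulation

It remains to build M and the two surfaces in polynomial time. The numbers w(v) and G₀ are polynomially bounded.

At each vertex, the two compression bodies are copies of the same one. So we may arrange c_v⁺ = ψ^j(c_v⁻) for any mapping class ψ of F_v.

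Put γ = w(v), and take a standard chain of 2γ curves in F_v missing the base point. Let ψ be the product of the positive twists about the odd curves and the negative twists about the even curves. It is pseudo-Anosov by Penner's theorem [P].

Gadre and Tsai [GT] proved that every pseudo-Anosov map of a closed genus γ surface has stable translation length on the curve graph greater than

1/(162(2γ − 2)² + 6(2γ − 2)).

By the triangle inequality, the distance from c_v⁻ to ψ^j(c_v⁻) is at least j times the stable translation length. So an explicit, polynomially bounded exponent j achieves (D).

Triangulate the compression bodies with polynomially many simplices, compatibly along the faces. Include the roses, base arcs and twisting curves in the 1-skeleton.

A twist about an edge cycle is realized by polynomially many flips in an annulus. Layering these flips between product layers triangulates F_v × [0,1] with the required gluing, and keeps o_v × [0,1] in the 1-skeleton. After two barycentric subdivisions we have a simplicial triangulation of M, built in polynomial time, in which K_{T_U} and K_{T_{U′}} are subcomplexes.

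Add trivial loops to these two graphs, by local subdivisions, until both have first Betti number b + 2c. The boundaries of their second derived neighbourhoods are stabilizations of Σ_{T_U} and Σ_{T_{U′}} of genus b + 2c.

By Theorem C, these surfaces are isotopic if and only if they are related by a homeomorphism, and this happens if and only if β(T_U,T_{U′}) ≤ c. Lemma 7.1 completes the reduction. ∎
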